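\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\MM}{\mathbb M}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bU}{\mathbf U}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\col}{col}
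\DeclareMathOperator{\Null}{Null}
\DeclareMathOperator{\Bdiag}{Bdiag}

\title{Recovering a matrix from its determinant\\ and a form from its Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Determinants of matrices of linear forms are a basic way of representing polynomials. We show that an $m\times m$ matrix of random linear forms in $n\geq5$ variables can be recovered in polynomial time from evaluations of its determinant, over any sufficiently large finite field. Earlier algorithms for dense matrices need $n\geq m^2$, and determinants in fewer variables have been proposed as pseudorandom polynomials. The determinant fixes the column space of a matrix representation of the adjugate. From this space we construct an auxiliary tensor whose two block terms, found by a comparison of column spaces, give back the matrix. The method also covers symmetric matrices in $n\geq4$ variables and entries of higher degree. As an application we prove that a general form of degree at least three in at least four variables is determined, up to scaling, by its Hessian determinant. This is the conjecture of Ciliberto and Ottaviani for $\mathbb P^r$, $r\geq3$.
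\end{abstract}

\section{Introduction}
An $m\times m\times n$ tensor with frontal slices $\bA_1,\dots,\bA_n$ defines the polynomial
\begin{equation}\label{eq:F}
F(x)=\det\bA(x),\qquad \bA(x)=x_1\bA_1+\dots+x_n\bA_n.
\end{equation}
Such determinantal representations are classical in algebraic geometry \cite{Beauville}. They are also a standard model of computation, since every polynomial with a small formula is the determinant of a small matrix of affine forms \cite{Valiant}.

The polynomial does not change if $\bA(x)$ is transposed, or multiplied on both sides by constant matrices of determinant one. For $n=3$ there is much more freedom: a general plane curve of degree $m\geq3$ has infinitely many inequivalent representations \cite{Beauville}. For larger $n$ one expects a generic representation to be essentially unique, and two questions arise:
\begin{itemize}
\item \emph{Can a random matrix $\bA(x)$ be recovered in polynomial time from evaluations of its determinant?}
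\item \emph{Is a general form determined by the determinant of its matrix of second derivatives?}
\end{itemize}

Solving \eqref{eq:F} as a polynomial system in $nm^2$ unknowns takes exponential time with general-purpose methods. The known efficient algorithms \cite{Kayal,KNS,GGKS} instead compute the Lie algebra of symmetries of $F$. They need the $m^2$ entries of $\bA(x)$ to be linearly independent, and hence $n\geq m^2$. With few variables the symmetries disappear, and Aaronson \cite{Aaronson} proposed determinants of random matrices as candidates for pseudorandom polynomials.

We follow an idea of Domanov and De Lathauwer \cite{DD}. They showed that two tensors can be compared through the column spaces of their matrix representations, without decomposing either of them. Inclusions of column spaces amount to linear equations $\bM_1^T\bA_i=\bA_i\bM_2$, and the primary decomposition of a solution splits the tensor into block terms. Our starting point is that, for a generic $\bA(x)$,
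\begin{equation}\label{eq:start}
\det\bB(x)=\det\bA(x)\ \Longrightarrow\ \text{the entries of $\adj\bB(x)$ and $\adj\bA(x)$ span the same space}
\end{equation}
after restriction to five variables. This common column space can be computed from $F$, but its rows and columns are then mixed by an unknown change of basis. We construct from it an auxiliary tensor with exactly two block terms, and these separate the rows from the columns.

The first contribution is a positive answer to the first question for all $n\geq5$ and all $m\geq 3$ (Theorem~\ref{thm:A}). Only five of the slices have to be generic, and the characteristic is arbitrary. The algorithm uses linear algebra and univariate factorization.

The second contribution is a positive answer to the second question for all degrees $d\geq3$ and all $n\geq4$ (Theorem~\ref{thm:B}). Ciliberto and Ottaviani \cite{CO} conjectured that the Hessian map on hypersurfaces of degree $d\geq3$ in $\mathbb P^r$, $r\geq2$, is birational onto its image, except for plane cubics. They proved that the map is generically finite and settled the case of cubic surfaces. Plane curves are treated in \cite{CO2,Beorchia}. For $r\geq3$, cubic surfaces are the only case that we know to have been settled before.

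Several ingredients come from earlier work. A determinantal hypersurface in five or more variables is always singular \cite{Gathen}. This distinguishes it from a random hypersurface, but does not produce the matrix. Generic finiteness of the number of representations is proved in \cite{RV}, and the link between the nodes of a surface and its symmetric representations goes back to \cite{Catanese}. For determinants, our claim of novelty therefore concerns the algorithm rather than generic uniqueness. The equations $\bM_1^T\bA_i=\bA_i\bM_2$ also define the center of a form \cite{Harrison}, are used for learning sums of powers \cite{GKS}, and are closely related to the 111-algebra \cite{JLP}. Determinants with rank-one slices are learned in \cite{ROD} by different methods. For dense slices and $5\leq n<m^2$ we know of no earlier polynomial-time algorithm.

Section~\ref{sec:def} fixes notation and states the two theorems. Section~\ref{sec:prelim} recalls known results and proves an auxiliary lemma. In Section~\ref{sec:main} we recover the matrix and bound the probability of failure. Section~\ref{sec:hess} deals with the Hessian map.

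\section{Basic definitions and problem statement}\label{sec:def}
\subsection{Basic definitions}
\subsubsection*{Polynomial matrices}
Let $\F$ be a field with algebraic closure $\overline\F$, and let $m\geq3$, $\delta\geq1$. We treat two cases in parallel:
\begin{itemize}
\item in the \emph{general case}, $\MM=\F^{m\times m}$ and $s=5$;
\item in the \emph{symmetric case}, $\operatorname{char}\F\neq2$, $\MM$ is the space of symmetric $m\times m$ matrices, and $s=4$.
\end{itemize}
In both cases the bilinear form $\tr(\bM\bN)$ is nondegenerate on $\MM$. We keep the same letters when scalars are extended.

A \emph{polynomial matrix} $\bA(x)$ is a form of degree $\delta$ in $x=(x_1,\dots,x_n)$, $n\geq s$, with coefficients in $\MM$. We put $F=\det\bA(x)$. We call $\bB(x)$ \emph{equivalent} to $\bA(x)$ if it equals $\bG\bA(x)\bG'$ or $\bG\bA(x)^T\bG'$ for constant nonsingular matrices $\bG,\bG'$.

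\subsubsection*{Restriction to $s$ variables}
Let $y=(x_1,\dots,x_s)$ and $S=\F[y]$. A subscript $k$ on $S$ or on an ideal denotes the part of degree $k$. We write $\bA=\bA(y)$ for the matrix obtained by setting the other variables to zero, and $f=\det\bA$. For $\bN,\bN'\in\MM\otimes S$ define
\[
e_\bN=\tr(\adj(\bA)\bN),\qquad
\beta(\bN,\bN')=\text{the coefficient of $tt'$ in }\det(\bA+t\bN+t'\bN').
\]
The first expression is $S$-linear and is the coefficient of $t$ in $\det(\bA+t\bN)$. The second is $S$-bilinear. The space
\[
E=\{e_\bN:\ \bN\in\MM\}\subseteq S_{(m-1)\delta}
\]
is spanned by the cofactors of $\bA$. It is the column space of the matrix representation of $\adj\bA$ whose columns are the coefficient vectors of the entries. We use the ideals
\[
I=(E),\qquad J=(f,\partial_1f,\dots,\partial_sf).
\]
Laplace expansion and the identity $\partial_if=e_{\partial_i\bA}$ show that $J\subseteq I$.

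\begin{definition}
The matrix $\bA(x)$ is \emph{regular} if
\begin{itemize}
\item[(R1)] the forms in $E$ have no common zero $y\in\overline\F^s\setminus\{0\}$ with $x_s=0$, and
\item[(R2)] $J_k=I_k$ for all sufficiently large $k$.
\end{itemize}
\end{definition}
Thus the singular scheme of $f$ is finite and is cut out by the cofactors. Regularity depends only on the restriction $\bA(y)$.

\subsection{Problem statement}
In the reconstruction problem we know $m$ and $n$ and may evaluate $F$ at points of $\F^n$. We have to find a polynomial matrix with determinant $F$.

\begin{theorem}\label{thm:A}
Let $\delta=1$, $n\geq s$ and $|\F|>m$. Then:
\begin{enumerate}
\item If $\bA(x)$ is regular, then an equivalent matrix $\bB(x)$ with $\det\bB(x)=F$ can be computed, over an extension $\K$ of degree at most $m$, from $O(nm^6)$ evaluations of $F$. The algorithm uses $\operatorname{poly}(m,n)$ field operations and factors at most two univariate polynomials, one of degree at most $m$ over $\F$ and one of degree two over $\K$.
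\item If $\F=\F_q$, then $\bB(x)$ can be found over $\F_q$ itself in Las Vegas time $\operatorname{poly}(m,n,\log q)$. If $\F=\mathbb Q$, then the algorithm of statement 1 runs in deterministic time polynomial in $m$, $n$ and the bit size of $\bA(x)$.
\item Draw the entries of $\bA_1,\dots,\bA_s$ (on and above the diagonal, in the symmetric case) independently and uniformly, each from its own subset of $\F$ of size $\omega$. Let the other slices be arbitrary. Then $\bA(x)$ is regular with probability at least
\[
1-\frac{2m}{\omega}\binom{5m+4}{4}=1-O(m^5/\omega).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
See Subsections~\ref{sub:alg} and~\ref{sub:random}.
\end{proof}

Statement 3 covers uniformly random matrices over $\F_q$ with $q\gg m^5$. It also covers random perturbations of an arbitrary matrix. Affine entries in $n\geq4$ variables are handled by homogenization, provided $|\F|>m+1$. We claim nothing about the recovery of matrices that are not regular.

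For a form $\phi$, let $\bH_\phi=(\partial_i\partial_j\phi)$ denote its Hessian matrix.

\begin{theorem}\label{thm:B}
Let $n\geq4$ and $d\geq3$, and let $\phi$ be a general complex form of degree $d$ in $n$ variables. If $\psi$ is any form of degree $d$ in these variables such that $\det\bH_\psi$ is a nonzero multiple of $\det\bH_\phi$, then $\psi$ is a multiple of $\phi$. Hence the Hessian map of hypersurfaces of degree $d$ in $\mathbb P^{n-1}$ is birational onto its image.
\end{theorem}
\begin{proof}
See Section~\ref{sec:hess}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}
\subsection{Comparison of tensors and relations among cofactors}
For a tensor $\mathcal T$ with frontal slices $\mathbf T_i$, let $\mathbf T_{(1)}$ be the matrix obtained by stacking the $\mathbf T_i^T$ vertically, and $\mathbf T_{(2)}$ the matrix obtained by stacking the $\mathbf T_i$. The inclusions $\col\mathbf T'_{(j)}\subseteq\col\mathbf T_{(j)}$, $j=1,2$, hold if and only if
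\begin{equation}\label{eq:compare}
(\mathbf T'_i=)\ \bM_1^T\mathbf T_i=\mathbf T_i\bM_2\quad\text{for all }i
\end{equation}
for some matrices $\bM_1,\bM_2$. Suppose that $\mathbf T_{(1)}$ and $\mathbf T_{(2)}$ have full column rank. By \cite[Theorem 4.1]{DD}, stated there over $\mathbb R$ and $\mathbb C$, the matrices $\bM_1$ and $\bM_2$ then have the same minimal polynomial, and their primary decompositions block diagonalize all $\mathbf T_i$ at once. We meet \eqref{eq:compare} twice, in \eqref{eq:jbd} and in \eqref{eq:center}. Both times we determine all solutions directly, so there is no restriction on the field.

The next result is due to Gulliksen and Neg\aa rd \cite{GN} in the general case (see also \cite[Section 2.D]{BV}) and to J\'ozefiak \cite{Joz} in the symmetric case. Call a pair $(\bX,\bY)$ of constant $m\times m$ matrices \emph{admissible} if we are in the general case, or if $\bY=\bX^T$.

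\begin{theorem}\label{thm:res}
If $I$ has height at least $s-1$, then:
\begin{enumerate}
\item $S/I$ has a graded free resolution of length $s-1$ whose ranks and degrees depend only on $m$, $\delta$ and the case.
\item The kernel of the map $\MM\otimes S\to S$, $\bN\mapsto e_\bN$, is generated by the matrices $\bX\bA+\bA\bY$, where $(\bX,\bY)$ is admissible and $\tr\bX+\tr\bY=0$.
\end{enumerate}
\end{theorem}

Condition (R1) says that $I+(x_s)$ has height $s$, so it implies the hypothesis. Then $S/I$ is Cohen--Macaulay of dimension one and $x_s$ is a parameter. Hence (R1) has three consequences:
\begin{itemize}
\item[(C1)] $x_s$ is not a zero divisor modulo $I$;
\item[(C2)] the Hilbert function of $I$ depends only on $m$, $\delta$ and the case;
\item[(C3)] if $\bN\in\MM\otimes S_k$, $k<\delta$ and $e_\bN=0$, then $\bN=\mathbf O$.
\end{itemize}
In particular, $\bN\mapsto e_\bN$ is an isomorphism from $\MM$ onto $E$.

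\subsection{An auxiliary result about regular matrices}
At a point $y$ where $\bA(y)$ has rank $m-1$ we write $\adj\bA(y)=v_yu_y^T$. The vectors $v_y$ and $u_y$ span the right and the left null space, and $e_\bN(y)=u_y^T\bN v_y$. From now on $\nu=sm\delta$.

\begin{lemma}\label{lem:aux}
Let $\bA(x)$ be regular and extend scalars to $\overline\F$. Let $Y$ be a nonempty Zariski open subset of $\{f=0\}$ on which $\bA(y)$ has rank $m-1$. Then:
\begin{enumerate}
\item $(J+(x_s))_\nu=S_\nu$, and $J_k=I_k$ for all $k\geq\nu$.
\item $f$ is nonzero and irreducible.
\item If $\bN\in\MM$ and $u_y^T\bN v_y=0$ for all $y\in Y$, then $\bN=\mathbf O$.
\item Let $\pi:\overline\F^m\to W$ be a linear surjection and let $\bQ$ be an endomorphism of $W$. If $\bQ\pi v_y$ is a multiple of $\pi v_y$ for all $y\in Y$, then $\bQ$ is scalar. The same is true for $u_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Put $D=m\delta$. By (R1) and (R2), the forms in $J_D$ have no common projective zero on the hyperplane $x_s=0$. So $s-1$ general elements $g_1,\dots,g_{s-1}$ of $J_D$ form a regular sequence together with $x_s$. Let $R=S/(g_1,\dots,g_{s-1})$. Then $R/x_sR$ vanishes in degrees above $(s-1)(D-1)$, which gives the first claim.

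It also follows that $x_s:R_k\to R_{k+1}$ is bijective for $k\geq(s-1)(D-1)$. The space $(S/J)_k$ is the cokernel of the map $R_{k-D}\oplus R_{k-D+1}^s\to R_k$ given by the generators of $J$. Hence $x_s:(S/J)_k\to(S/J)_{k+1}$ is bijective for $k\geq\nu$. By (R2), a power of $x_s$ annihilates $I_k/J_k$. So this quotient is zero for $k\geq\nu$.

2. Since $I\neq0$, (R2) gives $f\neq0$. By (R1) and (R2), $J$ has finitely many zeros in $\mathbb P^{s-1}$. If $f=f_1f_2$ with nonconstant factors, then $J$ vanishes on $\{f_1=f_2=0\}$. This set has dimension at least $s-3\geq1$, a contradiction.

3. The form $e_\bN$ vanishes on $Y$, so it is divisible by $f$. Its degree is less than $\deg f$, so $e_\bN=0$. Now apply (C3).

4. Statement 3 with $\bN=aa^T$ shows that the $v_y$ span $\overline\F^m$, and so do the $u_y$. The irreducible set $Y$ is covered by the closed sets $\{y:(\bQ-\lambda)\pi\adj\bA(y)=0\}$, where $\lambda$ runs over the eigenvalues of $\bQ$. One of them is therefore all of $Y$, and then $\bQ=\lambda$. For $u_y$, transpose the adjugate.
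\end{proof}

\section{Main results}\label{sec:main}
\subsection{What the determinant says about the cofactors}
Let $\be=[e_1\ \dots\ e_L]^T$ be any basis of $E$, where $L=\dim\MM$. It determines a basis $\bN_1,\dots,\bN_L$ of $\MM$ through $e_{\bN_a}=e_a$. Let $\bN_1^*,\dots,\bN_L^*$ be the dual basis with respect to the trace form. These two bases are unknown to us. The following theorem shows that we can nevertheless compute the map $\bM\mapsto\bA\bM\bA$ with respect to them.

\begin{theorem}\label{thm:U}
Let $\bA(x)$ be regular. Then:
\begin{enumerate}
\item $E=\{e\in S_{(m-1)\delta}:\ x_s^\nu e\in J\}$.
\item Write $x_s^\nu e_a=h_{a0}f+\sum_{i=1}^sh_{ai}\partial_if$ in any way. Then $\beta_{ab}:=\beta(\bN_a,\bN_b)$ is the only form of degree $(m-2)\delta$ such that
\begin{equation}\label{eq:beta}
x_s^\nu\beta_{ab}\equiv\sum_{i=1}^sh_{ai}\,\partial_ie_b\pmod I.
\end{equation}
\item The matrix $\be\be^T-f\boldsymbol\beta$, where $\boldsymbol\beta=(\beta_{ab})$, is nonsingular over $\F(y)$. The entries of
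\begin{equation}\label{eq:U}
\bU=f^2(\be\be^T-f\boldsymbol\beta)^{-1},\qquad \boldsymbol\ell=\bU\be/f
\end{equation}
are $U_{ab}=\tr(\bA\bN_a^*\bA\bN_b^*)$ and $\ell_a=\tr(\bA\bN_a^*)$.
\item Every polynomial matrix $\bB(x)$ with the same $\MM$ and $\delta$ and with $\det\bB(y)=f$ is regular and has the same space $E$. For a given basis $\be$ it also has the same $\boldsymbol\beta$, $\bU$ and $\boldsymbol\ell$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. The inclusion $\subseteq$ follows from Lemma~\ref{lem:aux}(1). The other inclusion follows from $J\subseteq I$ and (C1).

2. Let $\bN'\in\MM$. By the chain rule,
\begin{equation}\label{eq:chain}
\beta(\partial_i\bA,\bN')=\partial_ie_{\bN'}.
\end{equation}
Let $(\bX,\bY)$ be admissible and put $\tau=\tr\bX+\tr\bY$. Modulo $t^2$ we have
\[
\det\big((\mathbf I+t\bX)(\bA+t'\bN')(\mathbf I+t\bY)\big)=(1+t\tau)\det(\bA+t'\bN').
\]
Comparing the coefficients of $t$ and of $tt'$ gives
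\begin{equation}\label{eq:inv}
e_{\bX\bA+\bA\bY}=\tau f,\qquad
\beta(\bX\bA+\bA\bY,\bN')=\tau e_{\bN'}-e_{\bX\bN'+\bN'\bY}\in I.
\end{equation}
Fix an admissible pair $(\bX_0,\bY_0)$ with $\tau=1$. Then
\[
\bN=x_s^\nu\bN_a-h_{a0}(\bX_0\bA+\bA\bY_0)-\sum_ih_{ai}\,\partial_i\bA
\]
satisfies $e_\bN=0$. By Theorem~\ref{thm:res}(2) and \eqref{eq:inv}, $\beta(\bN,\bN_b)\in I$. Expanding this with \eqref{eq:chain} and \eqref{eq:inv} gives \eqref{eq:beta}. By (C1), two solutions of \eqref{eq:beta} differ by an element of $I_{(m-2)\delta}$, and this space is zero.

3. Expanding $f\det(\mathbf I+t\bA^{-1}\bN_a+t'\bA^{-1}\bN_b)$ gives
\[
e_ae_b-f\beta_{ab}=f^2\tr(\bA^{-1}\bN_a\bA^{-1}\bN_b).
\]
The traces on the right form the matrix of the map $\bN\mapsto\bA^{-1}\bN\bA^{-1}$ from the basis $(\bN_a)$ to the basis $(\bN_a^*)$. The inverse map is $\bM\mapsto\bA\bM\bA$, which gives $U_{ab}$. The formula for $\ell_a$ follows from $\sum_be_b\bN_b^*=\adj\bA$ and $\bA\adj(\bA)\bA=f\bA$.

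4. Let $I'$ be the ideal of cofactors of $\bB$. It contains $J$, so $\bB$ satisfies (R1). We have $x_s^\nu I\subseteq J\subseteq I'$, so (C1) for $\bB$ gives $I\subseteq I'$. By (C2), $I=I'$. Hence $\bB$ satisfies (R2). Statements 1--3 express the remaining objects through $f$ and $\be$ alone.
\end{proof}

Statement 4 is the precise form of \eqref{eq:start}.

\subsection{Separation of rows and columns}\label{sub:alg}
Let $z\neq0$ be a zero of $f$ on the line $x_3=\dots=x_s=0$. It can be chosen over an extension $\K$ of degree at most $m\delta$. By (R1), $\bA(z)$ has rank $m-1$. Put $u=u_z$ and $v=v_z$.

Over $\K$ we define, from $f$, $\be$ and $z$ only,
\[
T=\Null\bU(z),\qquad \alpha(y)=\boldsymbol\ell(y)^T\be(z).
\]
We regard $\bU(y)$ as a bilinear form $U_y$ on $\K^L$ and $\boldsymbol\ell(y)$ as a linear form $\ell_y$. For the analysis we identify $\xi\in\K^L$ with $\sum_a\xi_a\bN_a^*\in\MM$. Under this identification
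\[
U_y(\bM,\bM')=\tr(\bA\bM\bA\bM'),\quad \ell_y(\bM)=\tr(\bA\bM),\quad \be(z)=vu^T,\quad \alpha=u^T\bA v.
\]

\begin{theorem}\label{thm:split}
Let $\bA(x)$ be regular. Then:
\begin{enumerate}
\item The form $\alpha$ is not zero.
\item In the symmetric case, the Gram matrix of $U_y-\frac12\ell_y\otimes\ell_y$ in any basis of $T$ is $\alpha(y)\bC(y)$, where $\bC(y)=\lambda\bG^T\bA(y)\bG$ for some $\lambda\neq0$ and some nonsingular $\bG$.
\item In the general case, $\Gamma_y=U_y-\ell_y\otimes\ell_y$ induces a bilinear form on $\overline T=T/\K\be(z)$. Let $\boldsymbol\Gamma_i$ be the coefficients of its Gram matrix as a polynomial in $y$. The solutions of
\begin{equation}\label{eq:jbd}
\bM_1^T\boldsymbol\Gamma_i=\boldsymbol\Gamma_i\bM_2\quad\text{for all }i
\end{equation}
form a space of dimension two, which contains a solution with nonscalar $\bM_2$. Every such $\bM_2$ is diagonalizable over $\K$ with two eigenvalues. The preimages in $T$ of its eigenspaces are
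\[
P=\{va^T:a\in\K^m\}\quad\text{and}\quad P'=\{bu^T:b\in\K^m\}.
\]
\item In the general case, take these two preimages in either order and choose a basis of each. The matrix of $U_y$ on their product is $\alpha(y)\bC(y)$, where $\bC(y)$ is equivalent to $\bA(y)$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. The point $z$ is not a zero of $I$, so by (R2) it is not a zero of $J$. Hence $\partial_if(z)\neq0$ for some $i$. But $\partial_if(z)=u^T\partial_i\bA(z)v=\partial_i\alpha(z)$.

2. In both cases $T=\{\bM\in\MM:\bA(z)\bM\bA(z)=\mathbf O\}$. In the symmetric case $u=\kappa v$ with $\kappa\neq0$, and $a\mapsto va^T+av^T$ is an isomorphism from $\K^m$ onto $T$. For $\bM=va^T+av^T$ and $\bM'=va'^T+a'v^T$ we have
\[
U_y(\bM,\bM')=2(a^T\bA v)(a'^T\bA v)+2(v^T\bA v)(a^T\bA a'),\qquad \ell_y(\bM)=2a^T\bA v.
\]
So the form in question equals $(2/\kappa)\,\alpha\,a^T\bA a'$.

3. In the general case $T=P+P'$ and $P\cap P'=\K vu^T$. Thus $\overline T=\overline P\oplus\overline P'$, where $\overline P=\K^m/\K u$ and $\overline P'=\K^m/\K v$. For $\bM=va^T+bu^T$ and $\bM'=va'^T+b'u^T$ we have
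\begin{equation}\label{eq:expand}
\begin{aligned}
U_y(\bM,\bM')&=(a^T\bA v)(a'^T\bA v)+(u^T\bA b)(u^T\bA b')+\alpha\,(a^T\bA b'+a'^T\bA b),\\
\ell_y(\bM)&=a^T\bA v+u^T\bA b.
\end{aligned}
\end{equation}
Hence
\[
\Gamma_y(\bM,\bM')=\Sigma_y(a,b')+\Sigma_y(a',b),\qquad
\Sigma_y(a,b):=\alpha\,a^T\bA b-(a^T\bA v)(u^T\bA b).
\]
Since $\Sigma_y(u,\cdot)=0$ and $\Sigma_y(\cdot,v)=0$, the form $\Gamma_y$ is defined on $\overline T$. It is the sum of two block terms, one on $\overline P\times\overline P'$ and one on $\overline P'\times\overline P$. Therefore
\begin{equation}\label{eq:sol}
\bM_1=\Bdiag(\lambda'\mathbf I,\lambda\mathbf I),\qquad \bM_2=\Bdiag(\lambda\mathbf I,\lambda'\mathbf I)
\end{equation}
solves \eqref{eq:jbd} for all $\lambda,\lambda'$. It remains to show that there are no other solutions, and we may do so over $\overline\F$.

Let $Y$ be the set of points $y$ at which $\bA(y)$ has rank $m-1$ and $\alpha(y)\neq0$. It is open in $\{f=0\}$. It is nonempty because $f$ is irreducible and $\deg\alpha<\deg f$. Let $y\in Y$. In bases that begin with $u$ and with $v$, the form $\Sigma_y/\alpha(y)$ is the Schur complement of the entry $\alpha(y)$ of $\bA(y)$. So $\Sigma_y$ has rank $m-2$ on $\overline P\times\overline P'$. Its two null spaces contain the classes $\bar u_y\in\overline P$ and $\bar v_y\in\overline P'$, which are nonzero because $\alpha(y)\neq0$. Thus
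\[
\Null\Gamma_y=\langle\bar u_y\rangle\oplus\langle\bar v_y\rangle.
\]
By \eqref{eq:jbd}, $\bM_2$ maps this null space into itself.

Let $\bQ:\overline P\to\overline P'$ be an off-diagonal block of $\bM_2$. Then $\bQ\bar u_y\wedge\bar v_y=0$ for all $y\in Y$. Each coordinate of this identity is a bilinear relation between $u_y$ and $v_y$. By Lemma~\ref{lem:aux}(3), $\bQ\bar a\wedge\bar b=0$ for all $a$ and $b$. Since $\dim\overline P'=m-1\geq2$, we get $\bQ=\mathbf O$. The other off-diagonal block vanishes for the same reason. The diagonal blocks are scalar by Lemma~\ref{lem:aux}(4).

As $\Gamma_y$ is symmetric, the same argument applies to $\bM_1$. Finally $\Sigma_y\neq0$, so \eqref{eq:jbd} forces the pairing of the scalars shown in \eqref{eq:sol}.

4. By \eqref{eq:expand}, $U_y(va^T,b'u^T)=\alpha\,a^T\bA b'$. Exchanging $P$ and $P'$ transposes the matrix.
\end{proof}

\begin{corollary}\label{cor:unique}
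Let $\bA(x)$ be regular and let $\bB(x)$ be any polynomial matrix with the same $\MM$ and $\delta$. If $\det\bB(x)=\det\bA(x)$, then $\bB(x)$ is equivalent to $\bA(x)$ over $\overline\F$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:U}(4), the construction of Theorem~\ref{thm:split} gives the same $\bC(y)$ for $\bA$ and for $\bB$. So some equivalence transforms $\bB(y)$ into $\bA(y)$, and in the symmetric case it is a scaled congruence. It preserves determinants, because both restrictions have determinant $f\neq0$. After applying it to $\bB(x)$ we may assume that $\bB(y)=\bA(y)$.

Suppose that $\bB(x)\neq\bA(x)$. Let $\boldsymbol\Delta$ be the nonzero part of $\bB(x)-\bA(x)$ of lowest degree $j$ in $w=(x_{s+1},\dots,x_n)$. Then $j\geq1$. The part of $\det\bB(x)-\det\bA(x)$ of degree $j$ in $w$ is $\tr(\adj(\bA(y))\boldsymbol\Delta)$. So the coefficient $\bN\in\MM\otimes S_{\delta-j}$ of each monomial in $w$ in $\boldsymbol\Delta$ satisfies $e_\bN=0$. By (C3), $\boldsymbol\Delta=\mathbf O$, a contradiction.
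\end{proof}

\begin{example}
Regularity cannot be omitted. In the general case, let $\bA'$ and $\bA''$ be regular with nonproportional determinants in the five variables $y$. Then $\Bdiag(\bA',\bA'')$ and $\Bdiag(\bA',\bA''^T)$ have the same determinant. An equivalence between them would yield, for $\bA'$ or for $\bA''$, a constant matrix that maps each $u_y$ to a nonzero multiple of $v_y$. This contradicts Lemma~\ref{lem:aux}(3).
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:A}, statements 1 and 2]
1. The algorithm has five steps.
\begin{itemize}
\item[(i)] Interpolate $f$ and, for each $k>s$, the restriction of $F$ to the variables $(y,x_k)$. Each interpolation uses a grid of at most $(m+1)^6$ points. We obtain $f$ and the forms $\partial_kF(y,0)$.
\item[(ii)] Compute $\be$ and $\boldsymbol\beta$ by Theorem~\ref{thm:U}(1) and (2). Compute $\bU$ and $\boldsymbol\ell$ from the equations $(\be\be^T-f\boldsymbol\beta)\bU=f^2\mathbf I$ and $f\boldsymbol\ell=\bU\be$, which are linear in their coefficients.
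\item[(iii)] Find $z$ by factoring the binary form $f(x_1,x_2,0,\dots,0)$. If this form is zero, take $z=(1,0,\dots,0)$. Compute $T$ and $\alpha$.
\item[(iv)] In the general case, solve \eqref{eq:jbd} and factor the quadratic minimal polynomial of a nonscalar $\bM_2$ to find its eigenspaces. In both cases, compute $\bC(y)=\sum_{k\leq s}x_k\bC_k$ by Theorem~\ref{thm:split}.
\item[(v)] Find the constant $\mu\neq0$ with $\det\bC(y)=\mu f$. For each $k>s$ solve
\[
\tr(\adj(\bC(y))\bC_k)=\mu\,\partial_kF(y,0),\qquad \bC_k\in\MM.
\]
Return $\sum_{k\leq n}x_k\bC_k$ with its first row divided by $\mu$.
\end{itemize}
The equivalence that takes $\bA(y)$ to $\bC(y)$ takes $\bA_k$ to a solution of the system in (v). That solution is unique by (C3) applied to $\bC$. So the output is equivalent to $\bA(x)$ and has determinant $F$.

All forms that occur in (ii)--(v) have degree $O(m)$ in at most five variables, so they have $O(m^4)$ coefficients. Apart from the two factorizations, we therefore only interpolate, evaluate determinants, and solve polynomially many linear systems of polynomial size.

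2. Over $\mathbb Q$ there is a bounded number of consecutive stages, so bit sizes stay polynomial. Factorization over number fields takes polynomial time \cite{Lenstra}. Over finite fields it takes Las Vegas polynomial time.

It remains to descend from $\K$ to $\F=\F_q$. Choose $y_0\in\F^s$ with $f(y_0)\neq0$. Since $\bA(x)$ and $\bA(x)^T$ play the same role, assume that the output is $\bB(x)=\bG\bA(x)\bG'$. The matrices $\bB(y_0)^{-1}\bB_k$ are simultaneously similar over $\K$ to the matrices $\bA(y_0)^{-1}\bA_k$. The latter act irreducibly on $\F^m$, because $f$ is irreducible. Hence $\K^m$, viewed as an $\F$-space on which the $\bB(y_0)^{-1}\bB_k$ act, is a direct sum of copies of this simple module.

R\'onyai's algorithm \cite{Ronyai} finds a minimal invariant subspace in Las Vegas polynomial time. Restriction to it gives a matrix over $\F$ that is similar to $\bA(y_0)^{-1}\bA(x)$. We multiply its first row by $f(y_0)$.
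\end{proof}

\subsection{Regularity of random matrices}\label{sub:random}
Suppose that $\bA(y)$ has corank $k\geq1$ at a point $y$. Restricting the bilinear form $\partial_i\bA(y)$ to the left and right null spaces of $\bA(y)$ gives a $k\times k$ matrix, which we call its \emph{compression}. In the symmetric case we use the same basis on both sides.

\begin{lemma}\label{lem:local}
Assume that at every nonzero point $y\in\overline\F^s$ with $f(y)=0$ the corank $k$ of $\bA(y)$ is at most two. Assume also that the compressions of $\partial_1\bA(y),\dots,\partial_s\bA(y)$ span all $k\times k$ matrices (all symmetric ones, in the symmetric case). Then (R2) holds.
\end{lemma}
\begin{proof}
It suffices to show that $I=J$ in the local ring of each nonzero point, because $I/J$ then has finite length. If $f(y)\neq0$, both ideals are the unit ideal. The same holds if $k=1$, since $\partial_if(y)=u_y^T\partial_i\bA(y)v_y\neq0$ for some $i$.

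Let $k=2$ and let $\mathfrak m$ be the maximal ideal. Choose constant bases that begin with the null spaces of $\bA(y)$, and let $\bZ$ be the $2\times2$ Schur complement of the remaining invertible block. Locally, the entries of $\bZ$ lie in $\mathfrak m$ and generate $I$, and $f=g\det\bZ$ with a unit $g$. The matrices $\partial_i\bZ(y)$ are the compressions. Hence
\[
\partial_if\equiv g\tr\big(\adj(\bZ)\,\partial_i\bZ(y)\big)\pmod{\mathfrak mI}.
\]
By the spanning hypothesis, $J+\mathfrak mI=I$. Nakayama's lemma gives $J=I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, statement 3]
We first show that regular matrices exist over $\overline\F$. Fix a point of $\mathbb P^{s-1}$ and change coordinates so that it is $(1,0,\dots,0)$. There the value of $\bA$ is $\bA_1$, and the compressions of $\bA_2,\dots,\bA_s$ are arbitrary. The hypothesis of Lemma~\ref{lem:local} can fail at this point in three ways. Their codimensions in the space of tuples $(\bA_1,\dots,\bA_s)$ are as follows:
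\[
\begin{array}{l|cc}
&\text{general}&\text{symmetric}\\\hline
\text{corank 1, all compressions zero}&1+4&1+3\\
\text{corank 2, compressions do not span}&4+1&3+1\\
\text{corank at least 3}&9&6
\end{array}
\]
All of these exceed $\dim\mathbb P^{s-1}$, so a general tuple satisfies (R2). Corank at least two has codimension $s-1$, and the hyperplane $x_s=0$ has dimension $s-2$. So a general tuple also satisfies (R1).

Let $\rho$ be the value of $\dim I_\nu$ given by (C2). We claim that $\bA(x)$ is regular if and only if
\begin{equation}\label{eq:ranks}
(J+(x_s))_\nu=S_\nu\quad\text{and}\quad\dim J_\nu\geq\rho.
\end{equation}
Necessity is Lemma~\ref{lem:aux}(1). Conversely, the first condition implies (R1), so $\dim I_\nu=\rho$. The second then gives $J_\nu=I_\nu$. Since $I$ is generated in a degree below $\nu$, (R2) follows.

Each condition in \eqref{eq:ranks} is a lower bound on the rank of a matrix with $\dim S_\nu\leq\binom{5m+4}{4}$ rows. The entries of these matrices have degree at most $m$ in the entries of $\bA_1,\dots,\bA_s$. For each condition choose a minor that certifies it at one fixed regular tuple over $\overline\F$. The product of the two minors is a nonzero polynomial of degree at most $2m\binom{5m+4}{4}$, and every tuple at which it does not vanish is regular. The Schwartz--Zippel lemma \cite{Schwartz} completes the proof.
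\end{proof}

\section{Application: the Hessian map}\label{sec:hess}
Let $\F=\mathbb C$ and let $\phi$ be a form of degree $d\geq3$ in $n\geq4$ variables. Then $\bH_\phi$ is a polynomial matrix in the symmetric case, with $m=n$ and $\delta=d-2$.

Some genericity is needed in Theorem~\ref{thm:B}: all forms $\sum\lambda_ix_i^d$ with nonzero $\lambda_i$ have proportional Hessian determinants. We show that regularity of $\bH_\phi$ is enough, and that it holds for general $\phi$.

\begin{theorem}\label{thm:hess}
Let $n\geq4$ and $d\geq3$. Then:
\begin{enumerate}
\item $\bH_\phi$ is regular for all $\phi$ in a nonempty Zariski open set.
\item If $\bH_\phi$ is regular and $\psi$ is a form of degree $d$ with $\det\bH_\psi=\det\bH_\phi$, then $\psi=\lambda\phi$ with $\lambda^n=1$.
\end{enumerate}
\end{theorem}
\begin{proof}
1. For each nonzero point $y$, the linear map $\phi\mapsto\bH_\phi(y)$ is onto $\MM$. Indeed, by equivariance we may take $y=(1,0,\dots,0)$, and there the forms $x_1^{d-2}x_ix_j$ give a basis of $\MM$. So $(\phi,y)\mapsto\bH_\phi(y)$ is a submersion, both for $y\in\mathbb C^4\setminus\{0\}$ and for nonzero $y$ in the hyperplane $x_4=0$.

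The symmetric matrices of corank $k$ form a smooth variety of codimension $k(k+1)/2$. Its normal space at a matrix is the space of symmetric bilinear forms on the null space of that matrix. By generic smoothness, for $\phi$ in a nonempty open set the map $y\mapsto\bH_\phi(y)$ is transverse to all these varieties, and so is its restriction to $x_4=0$.

Corank at least three does not occur, since $6>4$. For corank one and two, transversality is exactly the spanning hypothesis of Lemma~\ref{lem:local}. This gives (R2). On the hyperplane $x_4=0$, the nonzero points of corank two form a set that has dimension at most zero and is invariant under scaling. This set is empty, which gives (R1).

2. By Corollary~\ref{cor:unique}, $\bH_\psi=\bG\bH_\phi\bG'$ for constant nonsingular $\bG$ and $\bG'$. The rows of $\bH_\phi\bG'=\bG^{-1}\bH_\psi$ are gradients, so
\[
\sum_l(\partial_i\partial_l\partial_k\phi)\,G'_{lj}=\sum_l(\partial_i\partial_l\partial_j\phi)\,G'_{lk}\quad\text{for all }i,j,k.
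\]
This says that $(\partial_i\bH_\phi)\bG'$ is symmetric for every $i$. Euler's identity gives
\begin{equation}\label{eq:center}
\bG'^T\bH_\phi=\bH_\phi\bG',
\end{equation}
which is \eqref{eq:compare} for the coefficient tensor of $\bH_\phi$. By \eqref{eq:center}, $\bG'$ maps the null space of $\bH_\phi(y)$ into itself for every $y$. So $\bG'$ is scalar by Lemma~\ref{lem:aux}(4). The same argument for the transposed identity $\bH_\psi=\bG'^T\bH_\phi\bG^T$ shows that $\bG$ is scalar.

Thus $\bH_\psi=\lambda\bH_\phi$, and taking determinants gives $\lambda^n=1$. Since $x^T\bH_\phi x=d(d-1)\phi$, and likewise for $\psi$, we get $\psi=\lambda\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Scale $\psi$ so that the two determinants are equal, and apply Theorem~\ref{thm:hess}. The fiber of the Hessian map through a general point is thus a single point. In characteristic zero this means that the map is birational onto its image.
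\end{proof}

\section{Conclusion}
The determinant of a regular matrix fixes the span of its cofactors in five variables, or in four if the matrix is symmetric. We have shown that it also fixes the map $\bM\mapsto\bA\bM\bA$ in the corresponding unknown basis. One comparison of column spaces then separates the rows from the columns. This gives a polynomial-time reconstruction of random determinants in any number $n\geq5$ of variables, where $n\geq m^2$ was needed before. A second comparison, for the Hessian matrix, proves the conjecture of Ciliberto and Ottaviani in $\mathbb P^r$ for all $r\geq3$.

The method relies on singular points. It therefore does not reach generic nonsymmetric determinants in four homogeneous variables, or Hessians of plane curves. Our probability bound also needs a field of size polynomial in $m$. Whether random determinants can be recovered in four variables, or over a fixed small field, is left open.

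\end{document}
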